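\documentclass[12pt,reqno,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[headings]{fullpage}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[colorlinks,allcolors=blue]{hyperref}

\newtheorem{thmintro}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defintro}{Definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{notation}[thm]{Notation}
\numberwithin{equation}{section}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Eff}{Eff}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Cont}{Cont}
\DeclareMathOperator{\Lie}{Lie}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\CC}{\mathbf C}
\newcommand{\QQ}{\mathbf Q}
\newcommand{\ZZ}{\mathbf Z}
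\newcommand{\NN}{\mathbf N}
\newcommand{\LL}{\mathbf L}
\newcommand{\PP}{\mathbf P}
\newcommand{\Aff}{\mathbf A}
\newcommand{\Gm}{\mathbf G_m}
\newcommand{\sB}{\mathscr B}
\newcommand{\sE}{\mathscr E}
\newcommand{\sK}{\mathscr K}
\newcommand{\sO}{\mathscr O}
\newcommand{\sP}{\mathscr P}
\newcommand{\sR}{\mathscr R}
\newcommand{\sS}{\mathscr S}
\newcommand{\sT}{\mathscr T}
\newcommand{\sU}{\mathscr U}
\newcommand{\sX}{\mathscr X}
\newcommand{\hX}{\widehat X}
\newcommand{\hT}{\widehat T}
\newcommand{\hG}{\widehat G}
\newcommand{\TNS}{T_{\mathrm{NS}}}
\newcommand{\hh}{\mathfrak h}

\begin{document}

\title[Twisted products of spherical varieties]{Motivic distribution of curves of any genus\\ and twisted products of spherical varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider a twisted product whose structure group is a torus and whose fibre is a smooth projective complex spherical variety. For curves of any genus, we prove that it satisfies the motivic Batyrev--Manin--Peyre principle in the weight topology if and only if its base does. The same is true of a strong form of equidistribution. In particular, both properties hold on every smooth projective spherical variety.

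For toric fibres, both properties pass from the base to the total space over any field, in the dimensional topology. Two examples show that neither the hypothesis on the fibre nor the one on the structure group can be dropped.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

The motivic Batyrev--Manin--Peyre principle predicts the limit of the normalised class of the space of curves on a variety close to being Fano, when the class of the curves moves deep into the dual of the effective cone. It originates in a question of Peyre. Faisant \cite{Fai25a} made it precise using Bilu's motivic Euler products \cite{Bil23}, and refined it into a principle of equidistribution. This article studies how the two principles behave in fibrations.

The first principle is known for split toric varieties \cite{Bou09,BDH22,Fai25a,Fai25b,BF26}, equivariant compactifications of vector spaces \cite{Fai23}, hypersurfaces of low degree \cite{BB23,Bur26} and split quintic del Pezzo surfaces \cite{BFG26}. For flag varieties, see a result of Peyre reported in \cite{Bou09}, and \cite{BEMSV26}. On the topological side, Boyer, Hurtubise and Milgram \cite{BHM01} proved stability theorems for rational curves on certain varieties with a free dense orbit of a solvable group.

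For fibrations, the only result we know of is the main theorem of \cite{Fai25a}, which is modelled on work of Chambert-Loir and Tschinkel \cite{CLT01}. It says that, for \emph{rational} curves, the first principle passes from the base to a twisted product with \emph{toric} fibre.

\subsection*{Framework}

Let $C$ be a smooth projective geometrically integral curve of genus $g$ over a field $k$, with a divisor of degree one and with function field $F$. Let $\mathscr M_k$ be the Grothendieck ring of varieties localised at $\LL$; in positive characteristic it is modified as in \cite{Fai25a}. We use the dimensional topology and, when $k=\CC$, the topology given by the weight of the Hodge realisation. The letter $w$ stands for twice the virtual dimension in the first case and for the weight in the second. In both cases $w([Z])=2\dim Z$ for a variety $Z$.

Let $V$ be Fano-like in the sense of \cite[Definition 1]{Fai25a}. In particular $V$ is smooth and projective, $\Pic(V)$ is free of some rank $r$, and the cone $\Eff(V)$ is polyhedral with $\omega_V^{-1}$ in its interior. Let $U\subset V$ be a dense open subset, $\sS\subset C$ a finite subscheme with support $S$, and $W$ a variety with a morphism to $\Hom(\sS,V)$. Write $\Hom^\delta(C,V)_U$ for the space of morphisms of multidegree $\delta\in\Pic(V)^\vee$ which meet $U$, and put
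\begin{gather*}
\Hom^\delta(C,V\mid W)_U=\Hom^\delta(C,V)_U\times_{\Hom(\sS,V)}W,\\
\tau_\sS(V)=\LL^{(1-g-\deg\sS)\dim V}
\Big(\frac{[\Pic^0(C)]\LL^{-g}}{1-\LL^{-1}}\prod_{p\in S}(1-\LL_p^{-1})\Big)^{r}
\prod_{p\in C\setminus S}(1-\LL_p^{-1})^r\frac{[V_p]}{\LL_p^{\dim V}}.
\end{gather*}
We write $\delta\to\infty$ when $\delta\in\Eff(V)^\vee$ and its distance to the boundary of this cone tends to infinity.

\begin{defintro}
The pair $(V,U)$ satisfies \emph{strong equidistribution} for $C$ if, for all $\sS$ and $W$,
\[
[\Hom^\delta(C,V\mid W)_U]\,\LL^{-\delta\cdot\omega_V^{-1}}\longrightarrow[W]\,\tau_\sS(V)\qquad(\delta\to\infty).
\]
It satisfies the \emph{Batyrev--Manin--Peyre principle} if this holds for $\sS=\varnothing$.
\end{defintro}

Equidistribution in the sense of \cite{Fai25a} is the case where $W$ is a product of constructible sets of jets.

\subsection*{Main results and structure of the paper}

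A normal variety with an action of a connected reductive group $G$ is \emph{spherical} if a Borel subgroup has a dense orbit on it. Examples are toric varieties, flag varieties, wonderful compactifications and complete quadrics.

Let $X$ be smooth, projective and spherical, and let $T\subset G$ be a torus. Choose a maximal torus containing $T$, and let $U\subset X$ be the intersection of the open orbits of the Borel subgroups which contain this maximal torus. Let $\sT$ be a $T$-torsor over a Fano-like variety $\sB$, and let $\sU\subset\sB$ be a dense open subset. Put
\[
\sX=\sT\times^TX,\qquad\widetilde\sU=\sT_{|\sU}\times^TU .
\]

\begin{thmintro}\label{thm:A}
Let $k=\CC$, with the weight topology, and let $C$ have any genus. Then $(\sX,\widetilde\sU)$ satisfies the Batyrev--Manin--Peyre principle if and only if $(\sB,\sU)$ does. The same equivalence holds for strong equidistribution.

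In particular, every smooth projective spherical variety satisfies strong equidistribution for every curve.
\end{thmintro}

For toric fibres we keep the fields and the topology of \cite{Fai25a}.

\begin{thmintro}\label{thm:B}
Let $k$ be any field, with the dimensional topology, and let $X$ be a smooth projective split toric variety with torus $T$. If $(\sB,\sU)$ satisfies the Batyrev--Manin--Peyre principle, or strong equidistribution, for $C$, then so does $(\sX,\widetilde\sU)$.
\end{thmintro}

For other spherical fibres we make no claim about the dimensional topology, and we give no rate of convergence.

One would like a going-up theorem for every Zariski-locally trivial fibration whose base and fibre satisfy equidistribution. No such theorem holds.

\begin{thmintro}\label{thm:C}
There is a complex Fano-like variety $\sX$ of each of the two kinds below such that, for every curve $C$, the space $\Hom^\delta(C,\sX)$ is empty along a sequence $\delta\to\infty$:
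\begin{enumerate}
\item a twisted product over $\PP^1$ with structure group $\Gm$, whose fibre is a Fano-like surface satisfying strong equidistribution for rational curves;
\item a Zariski-locally trivial $\PP^1$-bundle over a smooth projective toric threefold.
\end{enumerate}
\end{thmintro}

So Theorem \ref{thm:A} fails for fibres of complexity one, and it fails for the structure group $\mathrm{GL}_2$. The first example also contradicts \cite[Theorem 6.9]{Fai25a}, which is stated for arbitrary fibres. The argument given there takes a limit in the fibre for a fixed degree on the base, whereas the two degrees grow together. What is needed is an asymptotic formula which is \emph{uniform in the twist}.

\subsubsection*{A uniform asymptotic formula}
Such a formula for spherical fibres is Theorem \ref{thm:uniform}, stated in Section \ref{sec:setting}. Section \ref{sec:free} shows that almost all sections are free. Section \ref{sec:euler} treats very unstable twists. For these, sections are described by their principal parts, as in \cite{BHM01} and in the Zastava spaces of \cite{GN10,SW22}.

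\subsubsection*{Changing the twist}
Section \ref{sec:equi} reduces every twist to a very unstable one by changing the model at one point. As in \cite{Fai25a}, this requires equidistribution at that point, which we obtain by degenerating the curve. Theorems \ref{thm:A}, \ref{thm:B} and \ref{thm:C} are proved in Section \ref{sec:twisted}.

\subsubsection*{Conventions}
The base field is $\CC$, except in the toric case. The letter $\varepsilon$ denotes a positive constant depending only on $X$. We refer to \cite{CLNS18} for motivic volumes, to \cite{PS08} for Hodge theory and to \cite{Dim04} for constructible sheaves. We will use twice the following consequence of the definition of the perverse $t$-structure:
\begin{equation}\tag{$*$}\label{eq:perv}
\sK\in{}^pD^{\leqslant a},\quad\dim\operatorname{Supp}\sK\leqslant b\quad\Longrightarrow\quad H^q_c(\sK)=0\ \text{ for }q>a+b .
\end{equation}

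\section{Spherical varieties and their twists}\label{sec:setting}

\subsection{Geometric setting}

Let $X$ be a smooth projective spherical $G$-variety of Picard rank $r$; it is rational. Let $\hX\to X$ be its universal torsor, with group $\TNS\simeq\Gm^r$. A central extension $\hG$ of $G$ by $\TNS$ acts on $\hX$. Fix a maximal torus and a Borel subgroup $\hT\subset B\subset\hG$.

The Cox ring of $X$ is finitely generated \cite{Bri07} and factorial \cite{BH03}. Its spectrum $Y$ is an affine spherical $\hG$-variety of dimension $n=\dim X+r$, and $Y\setminus\hX$ has codimension at least $2$. Locally factorial spherical varieties are terminal \cite[Proposition 6.1]{Pas17}, so $Y$ is terminal.

Let $D_i=\{s_i=0\}$, $i\in I$, be the $B$-stable prime divisors of $Y$, and write $s_i(ty)=\lambda_i(t)s_i(y)$ for $t\in\hT$. The open $B$-orbit is $Y^\circ=Y\setminus\bigcup D_i$, and the rational $B$-eigenfunctions are the monomials in the $s_i$. We write $\mathbf 1_i$ for the basis vectors of $\ZZ^I$ and $|e|=\sum e_i$.

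We recall the local structure theorem \cite{BLV86}. Let $\sigma$ be a product of some of the $s_i$, let $P$ be the stabiliser of the line $\CC\sigma$, and let $L\supset\hT$ be its Levi subgroup. Then there is an affine $L$-stable subvariety $Z$ with
\begin{equation}\label{eq:LST}
R_u(P)\times Z\xrightarrow{\ \sim\ }\{\sigma\neq0\}.
\end{equation}
The highest weight vectors of $\CC[Z]$ are monomials in the $s_i$. Hence a simple factor of $L$ whose coroots are orthogonal to all the $\lambda_i$ acts trivially on $Z$.

Taking $\sigma=\prod_{i\in I} s_i$ and $N=R_u(P)$ gives coordinates
\[
(s,u):Y^\circ\xrightarrow{\ \sim\ }\Gm^I\times N,
\]
in which $N$ acts by left translation and $t\cdot(s,u)=(\lambda(t)s,tut^{-1})$. The canonical bundle of $\hX$ is generated by
\begin{equation}\label{eq:form}
\varpi=\prod_i s_i^{a_i}\cdot\bigwedge_i\frac{ds_i}{s_i}\wedge du ,
\end{equation}
for some integers $a_i\geqslant1$, where $du$ is an invariant volume form on $N$.

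Choose a torus $T'$ with $\TNS\subset T'\subset\hT$ such that $\lambda:T'\to\Gm^I$ is an isogeny, and let $\Gamma$ be its kernel. Put $H=T'\ltimes N$ and $\hh=\Lie H$. Then $Y^\circ=H/\Gamma$, and $\hh$ trivialises the tangent bundle of $Y^\circ$. Since $\Gamma$ is a quotient of $\pi_1(\Gm^I)=\ZZ^I$, we regard its characters as characters of $\ZZ^I$, that is, as Kummer local systems on $\Gm^I$.

\begin{lem}\label{lem:basic}
\begin{enumerate}
\item The one-form on $Y^\circ$ defined by a non-zero $\xi\in\hh^\vee$ has a pole along some $D_i$.
\item $H^2(\hX,\ZZ/l)=0$ for all $l\geqslant 1$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Otherwise $\xi$ is a regular $\TNS$-invariant form on $\hX$. Its restriction to the fibres is a constant element $\theta$ of $\Lie(\TNS)^\vee=\Pic(X)\otimes\CC$. The existence of such a form means that the Atiyah class of $\theta$ in $H^1(X,\Omega^1_X)$ vanishes, so $\theta=0$. Then $\xi$ descends to $X$, which has no non-zero regular one-form.

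(2) As $X$ is rational, it is simply connected and $\pi_2(X)=H_2(X,\ZZ)=\Pic(X)^\vee$. This group maps isomorphically onto $\pi_1(\TNS)$. Hence $\hX$ is $2$-connected.
\end{proof}

\subsection{Twisted models and their sections}

Let $\sP$ be a $\hT$-torsor on $C$. For a $\hT$-variety $Z$, let $Z_\sP\to C$ be the associated bundle. Tangent bundles of such families are always relative to $C$. For a character $\chi$ of $\hT$, let $\deg_\chi\sP$ be the degree of the associated line bundle. Put
\[
d_i=\deg_{\lambda_i}\sP,\qquad m=\min_id_i,\qquad E=E(\sP)=\langle a,d\rangle+\deg(\Lie N)_\sP .
\]
By \eqref{eq:form}, $E=\deg f^*T_{\hX}$ for every section $f$ of $\hX_\sP$. We say that $\sP$ is \emph{$h$-dominant}, for $h\geqslant 0$, if $\deg_\beta\sP\geqslant-h$ for all positive roots $\beta$.

\begin{defn}
A \emph{test family} for $\sS$ consists of a variety $\Omega$, a $\hT$-torsor $\sP$ on $C\times\Omega$ whose degrees are constant on $\Omega$, and a section $j$ of $\hX_\sP$ over $\sS\times\Omega$. We denote by $M_\Omega$ the variety of pairs $(o,f)$, where $o\in\Omega$ and $f$ is a section of $\hX_{\sP_o}$ which meets $Y^\circ_{\sP_o}$ and restricts to $j_o$ on $\sS$. If $\Omega$ is a point we write $M$.
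\end{defn}

\begin{notation}\label{not:asymp}
Until the end of Section \ref{sec:equi}, the data $X$, $C$, $\sS$, $h$ are fixed and torsors are $h$-dominant. Bounds and thresholds may depend on these data and on auxiliary fixed points and integers, but never on $\sP$, $\Omega$ or $j$. We say that a set is \emph{small}, that a property holds \emph{in top degrees}, or that $\mathfrak a\approx\mathfrak b$, if for every $K$ the following holds once $m$ is large enough, respectively:
\begin{itemize}
\item the set has dimension at most $E-K$;
\item the property holds in all cohomological degrees $q\geqslant2E-K$;
\item $w(\mathfrak a-\mathfrak b)\leqslant2(E+\dim\Omega)-K$.
\end{itemize}
\end{notation}

\begin{thm}\label{thm:uniform}
For $h$-dominant test families,
\[
[M_\Omega]\approx[\Omega]\,\LL^{E+n(1-g-\deg\sS)}\,\Pi_S,\qquad\text{where}\quad\Pi_S=\prod_{p\in C\setminus S}\frac{[\hX_p]}{\LL_p^{n}} .
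\]
If $X$ is a split toric variety and $G$ is its torus, this holds over any field for the dimensional topology.
\end{thm}

\section{Free sections}\label{sec:free}

A \emph{quasi-section} is a section $f$ of $Y_\sP$ which meets $Y^\circ_\sP$. Quasi-sections form a variety $Q$. For $x\in C$ put $e_x=(\ord_xs_i(f))_i\in\NN^I$. The point $x$ is \emph{simple of type $i$} if $e_x=\mathbf 1_i$ and $f(x)\in\hX$. It is \emph{degenerate} if $e_x\neq0$ and it is not simple. Let $c(f)$ be the sum of the $|e_x|$ over the degenerate points.

Let $\sE_f$ be the vector bundle which equals $\hh_\sP$ away from the simple points and $f^*T_{\hX}$ away from the degenerate points. We call $f$ \emph{$\ell$-free} if $H^1(C,\sE_f(-D))=0$ for every effective divisor $D$ of degree at most $\ell$.

\begin{prop}\label{prop:free}
One has $\dim Q\leqslant E+O(1)$. For fixed $\ell$, the quasi-sections which are not $\ell$-free form a small set.
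\end{prop}

As in \cite{LRT23}, the proof studies the subvariety swept out by a large family of non-free sections.

\subsection{A bound on tangent spaces}

\begin{lem}\label{lem:tangent}
Let $W\subset Q$ be irreducible, and let $V$ be a proper closed subset of some $(D_i)_\sP$. Assume either that $V$ is $H_\sP$-stable, or that the members of $W$ sweep out a dense subset of $Y_\sP$. Let $f\in W$ be general, and let $v(f)$ be the number of its simple points $x$ with $f(x)\in V$. Then
\[
\dim W\leqslant E-\varepsilon c(f)-v(f)+O(1),
\]
with a constant independent of $W$ and $V$.
\end{lem}

\begin{proof}
Let $Y'$ be the complement in $\hX$ of the singular locus of $\bigcup D_i$. Choose a $B$-equivariant log resolution $\widetilde Y$ of $(Y,\sum D_i)$ which is an isomorphism over $Y'$ and such that $\widetilde Y\setminus Y'$ is a divisor. As $Y$ is terminal, $\varpi$ vanishes along every component of this divisor. After shrinking $W$, we may assume that $W$ is smooth and that the lifts $\tilde f$ to $\widetilde Y_\sP$ form a family with constant contact orders along $\widetilde Y\setminus Y^\circ$.

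Suppose that $\tilde f$ has contact order $e\geqslant1$ at $x$ with a boundary component $\{z=0\}$. Then $dz(\theta)$ vanishes to order at least $e-1$ at $x$, for every $\theta\in T_fW\subset H^0(\tilde f^*T_{\widetilde Y})$. These conditions define a subsheaf of $\tilde f^*T_{\widetilde Y}$ which contains $\hh_\sP$ and has degree
\[
E-\deg\tilde f^*\operatorname{div}(\varpi)-\sum(e-1).
\]
At a degenerate point, either $\tilde f$ meets $\operatorname{div}(\varpi)$ or some $e$ is at least $2$. So this degree is at most $E-\varepsilon c(f)$.

Stratify $V$ by iterated singular loci. Let $x$ be a simple point with $f(x)$ in a stratum $V'$. As $f$ is general, nearby members of $W$ meet $V'$ near $x$. So $\theta(x)$ lies in the sum of $T_{f(x)}V'$ and the tangent line to $f$. Since $V'$ has codimension at least $2$, this is a non-trivial linear condition on the vertical vector $\theta(x)$.

Hence $T_fW\subset H^0(\mathscr F)$ for a bundle $\mathscr F$ of rank $n$ and degree at most $E-\varepsilon c(f)-v(f)$. In the first case $\mathscr F$ contains $\hh_\sP$, and in the second it is generically generated by its sections. In both cases $h^1(\mathscr F)$ is bounded, and Riemann--Roch concludes.
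\end{proof}

\subsection{Proof of Proposition \ref{prop:free}}

The first claim is Lemma \ref{lem:tangent} with $V=\varnothing$. For the second, fix $K$ and let $W$ be an irreducible family of non-$\ell$-free quasi-sections with $\dim W\geqslant E-K$. We must bound $m$.

We may replace $W$ by irreducible subfamilies of bounded codimension. By Lemma \ref{lem:tangent}, the general member of such a family has at least $m-O(1)$ simple points of each type. So it is enough to find $i$ and $V$ to which the lemma applies, such that $f$ meets $V$ at all but boundedly many of its simple points of type $i$.

Note that the quotient bundles of $\hh_\sP$ of bounded degree form a family of bounded dimension. Indeed, $\hh_\sP$ is a sum of line bundles of degree at least $-h$. So the slopes of such a quotient are bounded, and the summands of large degree map to zero in it.

\emph{Dominant families.} Serre duality gives a non-zero map $\sE_f\to\omega_C(D)$. The image $\Lambda$ of $\hh_\sP$ has degree between $-h$ and $2g-2+\ell$. We may therefore assume that the quotient $\xi:\hh_\sP\to\Lambda$ does not depend on $f$. It extends to $\sE_f$ away from the boundedly many points where $\Lambda\neq\omega_C(D)$.

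By Lemma \ref{lem:basic}, the relative one-form $\xi$ has a pole along some $(D_i)_\sP$. Let $V\subsetneq(D_i)_\sP$ be the closure of the zero locus of its leading coefficient. If $x$ is simple of type $i$ and $f(x)\notin V$, then $\xi$ does not extend to $\sE_f$ at $x$. So we are done if $W$ sweeps out a dense subset.

\emph{Reduction to an orbit.} Otherwise, trivialise $\sP$ generically, and let $R_W\subsetneq Y^\circ_F$ be the closure of the set of $F$-points $y_f$ given by the $f\in W$. By generic smoothness, for general $f$ the tangent space of $R_W$ at $y_f$ is spanned by $T_fW$. Write it as $\mathfrak k_f\cdot y_f$ with $\mathfrak k_f\subset\hh_F$. The corresponding subbundle of $\tilde f^*T_{\widetilde Y}$ has degree at least $\dim W-n$. So the quotient of $\hh_\sP$ defined by $\mathfrak k_f$ has bounded degree.

Replace $W$ by a component of a general fibre of $f\mapsto\mathfrak k_f$, and repeat as long as $R_W$ decreases. After at most $n+1$ steps, one fixed subspace $\mathfrak k$ spans the tangent space of $R_W$ at a dense set of points. As the characteristic is zero, the connected stabiliser $H_1\subsetneq H_F$ of $R_W$ then has a dense orbit $H_1y$ in $R_W$. We may assume that $y$ is an $F$-point and that all the $y_f$ lie in this orbit.

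\emph{Families in an orbit.} We claim that one of the following holds.
\begin{itemize}
\item[(a)] There are $l\geqslant2$ and $c\in\ZZ^I\setminus l\ZZ^I$ such that $s^c(y_f)/s^c(y)\in F^{\times l}$ for all $f$.
\item[(b)] There are a transitive affine action of $H_F$ on $\Aff^1_F$, trivial on $\TNS$, and an equivariant map $\varphi:Y^\circ_F\to\Aff^1_F$ with $\varphi(y_f)=0$ for all $f$.
\end{itemize}
If $H_1N\neq H$, a non-trivial monomial is constant on $H_1y$, and (a) holds. Otherwise $H_1$ contains a maximal torus of $H_F$, and the image of $H_1\cap N$ in $N/[N,N]$ lies in a $T'$-stable hyperplane. This gives an affine action of $H_F$ on $\Aff^1_F$, transitive on $N$, in which $H_1$ fixes $0$. The central torus $\TNS$ acts trivially. Let $\chi:H\to\Gm$ be the linear part of the action, and $\Gamma_y$ the stabiliser of $y$.

If $\Gamma_y$ fixes $0$, then $\varphi(\gamma y)=\gamma\cdot0$ gives (b). If not, $\Gamma_y$ acts through a cyclic group of order $l\geqslant2$ whose fixed point is not $0$. So $\chi$ is trivial on $\Gamma_y\cap H_1$. Writing $y_f=\gamma y$ with $\gamma\in H_1(\overline F)$, we deduce that $\chi(\gamma)\in F^\times$. As $\chi_{|\Gamma}$ has order $l$, the character $\chi^l$ is a monomial $s^c$ with $c\notin l\ZZ^I$. This gives (a).

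In case (a), choose $i$ with $l\nmid c_i$. The simple points of type $i$ lie in a finite subset of $C$ independent of $f$. Take for $V$ the corresponding fibres of $(D_i)_\sP$.

In case (b), $\varphi$ descends to a non-constant rational function on $X_F$, so it has a pole along some $D_i$. In $\hX_F$, the closure of $\{\varphi=0\}$ meets $D_i$ only inside the indeterminacy locus of $\varphi$, which is $H$-stable of codimension at least $2$. Take for $V$ the closure of the part of this locus lying in $D_i$, together with finitely many fibres of $(D_i)_\sP$.

In both cases $V$ is $H_\sP$-stable, and $f$ meets it at every simple point of type $i$.\qed

\begin{cor}\label{cor:avoid}
Let $Z\subsetneq\hX$ be closed and $\hT$-stable, and let $x_1,\dots,x_K\in C$ be distinct. For $m$ large, the sections $f$ of $\hX_\sP$ which meet $Y^\circ_\sP$ and satisfy $f(x_1),\dots,f(x_K)\in Z$ form a set of dimension at most $E+n-K$.
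\end{cor}

\begin{proof}
For such sections $\sE_f\subset f^*T_{\hX}$. So the $K$-free ones lie in a smooth variety of dimension $E+n(1-g)$, on which evaluation at $x_1,\dots,x_K$ is smooth.
\end{proof}

\section{Motivic Euler products and very unstable twists}\label{sec:euler}

\subsection{M\"obius inversion and toric varieties}

The following is a version in families of the inversion used in \cite{Bou09,BDH22,Fai25a,Fai25b}. Let $(z_e)_{e\in\NN^I}$ be elements of $\mathscr M_k$ with $z_0=1$, and define $c_e$ by
\[
\sum_ec_et^e=\prod_i(1-t_i)\sum_ez_et^e .
\]
Let $\Omega'$ be a variety parametrising line bundles $L_i$ of degrees $d_i'$ on $C$, together with sections of them over $\sS$. Let $\Sigma$ be the variety of pairs $(o,s)$, where $o\in\Omega'$ and each $s_i$ is a non-zero section of $L_{i,o}$ with the prescribed restriction to $\sS$.

The coefficients of the Euler product $\prod_{p\notin S}\sum z_et^e$ are classes over the spaces of tuples of effective divisors on $C\setminus S$. Pull them back by $s\mapsto\operatorname{div}(s)_{|C\setminus S}$, and let $[\Sigma,z]\in\mathscr M_k$ be the resulting total class.

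\begin{lem}\label{lem:moebius}
Assume that $w(c_e\LL^{-|e|})\leqslant-2-\varepsilon|e|$ for $e\neq0$. Then, for every $K$,
\[
w\Big([\Sigma,z]\,\LL^{-|d'|-|I|(1-g-\deg\sS)}-[\Omega']\prod_{p\notin S}\sum_ec_e\LL_p^{-|e|}\Big)\leqslant2\dim\Omega'-K
\]
as soon as $\min d_i'$ is large, uniformly in $\Omega'$.
\end{lem}

\begin{proof}
Let $\mu_e$ be the coefficient of $t^e$ in $\prod_{p\notin S}\sum c_et^e$, viewed over $\Sym^e(C\setminus S)$. Euler products are multiplicative relative to these symmetric powers \cite[\S3.9]{Bil23}, \cite[\S6]{BH21}. Therefore
\[
[\Sigma,z]=\sum_e\int_{D\in\Sym^e(C\setminus S)}\mu_e(D)\,\big[\{(o,s)\in\Sigma:\operatorname{div}(s)\geqslant D\}\big].
\]
On the stratum where $D$ has $\rho$ points, of multiplicities $e_1,\dots,e_\rho$, the fibres of $\mu_e\LL^{-|e|}$ have weight at most $\sum w(c_{e_p}\LL^{-|e_p|})\leqslant-2\rho-\varepsilon|e|$. The variety in brackets has dimension at most $\dim\Omega'+|d'-e|+|I|$. So after normalisation the $e$-th term has weight at most $2\dim\Omega'-\varepsilon|e|+O(1)$, and we may assume that $e$ is bounded.

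By Riemann--Roch, the variety in brackets is then an affine bundle over $\Omega'$ of rank $|d'-e|+|I|(1-g-\deg\sS)$, with the loci $s_i=0$ removed. These loci have codimension at least $d_i'-O(1)$. Finally $\sum\mu_e\LL^{-|e|}$ is the Euler product of the statement.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:uniform} for toric varieties]
Here $Y=\Aff^I$ and $E=|d|$. Let $z_e=1$ if the divisors $D_i$ with $e_i>0$ meet in $\hX$, and $z_e=0$ otherwise. Then $[M_\Omega]=[\Sigma,z]$ with $\Omega'=\Omega$. The $c_e$ are integers which vanish for $|e|=1$, and $\sum c_e\LL^{-|e|}=[\hX]\LL^{-n}$. Apply Lemma \ref{lem:moebius}.
\end{proof}

\subsection{Local factors}

We return to spherical varieties. Let $O=\CC[[\pi]]$. For $e\in\NN^I$, let $\Cont_e$ be the set of arcs of $\hX$ with $\ord s=e$, and let
\[
Z_e=\{u\in N(O)\backslash N(\CC((\pi))):(\pi^e,u)\in\hX(O)\}.
\]
The poles of such a $u$ are bounded in terms of $e$, so $Z_e$ is a variety; $\Gamma$ acts on it. The quotient of $\Cont_e$ by $N(O)$ and $\ker(T'(O)\to T')$ is $T'\times^\Gamma Z_e$. This has the same Hodge realisation as $T'\times(Z_e/\Gamma)$. By \eqref{eq:form} and the change of variables formula, we get in the weight completion
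\begin{equation}\label{eq:vol}
\vol(\Cont_e)=(1-\LL^{-1})^{|I|}\LL^{-|e|}z_e,\qquad z_e=[Z_e/\Gamma]\,\LL^{|e|-\langle a,e\rangle}.
\end{equation}
In particular $\dim Z_e=\langle a,e\rangle-\operatorname{codim}\Cont_e$.

For $|e|=1$ the set $\Cont_e$ is irreducible of codimension $1$. For $|e|\geqslant2$ it has codimension at least $\max(2,\varepsilon|e|)$, because $\sum D_i$ is reduced and has positive log canonical threshold \cite{Mus02}. Hence the $z_e$ satisfy the hypothesis of Lemma \ref{lem:moebius}, and
\begin{equation}\label{eq:localfactor}
\sum_ec_e\LL^{-|e|}=\sum_e\vol(\Cont_e)=[\hX]\LL^{-n}.
\end{equation}

Given $\sP$, a point $x\in C$ and a germ $s$ of order $e$ at $x$, define $Z_x(s)$ like $Z_e$, with $s$ in place of $\pi^e$.

\begin{lem}\label{lem:kummer}
\begin{enumerate}
\item When $(\sP,x,s)$ varies in a family, the cohomology sheaves of the family of the $Z_x(s)$ are $\bigoplus_\chi H^*_c(Z_e,\CC)_\chi\otimes\sK_\chi$. Here $\chi$ runs over the characters of $\Gamma$, and $\sK_\chi$ is, Zariski-locally, the pull-back of $\chi$ by the leading coefficients of $s$. Only characters with $\chi(e)=1$ occur.
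\item For each $i$, let $\chi_i$ be a character occurring in $H_c^{2(a_i-1)}(Z_{\mathbf 1_i},\CC)$. If $\chi_i(\mathbf 1_j)\chi_j(\mathbf 1_i)=1$ for all $i,j$, then all the $\chi_i$ are trivial.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The changes of trivialisation and of coordinate form a connected group $\hT(O)\rtimes\operatorname{Aut}(O)$, which acts on the germs of order $e$. Its normal subgroup $T'(O)$ acts transitively, with stabiliser $\Gamma$. So $\Gamma$ meets every component of the full stabiliser $\mathscr G_e$ of $\pi^e$. The family is the bundle with fibre $Z_e$ associated with a $\mathscr G_e$-torsor, and $\mathscr G_e$ acts on cohomology through its group of components. This gives the decomposition.

Rotating $\pi$ once around the origin, and compensating by a path in $T'$, gives a path in $\mathscr G_e$ from $1$ to the image of $\pm e$ in $\Gamma$. So $\chi(e)=1$ whenever $\chi$ occurs.

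(2) As $\Cont_{\mathbf 1_i}$ is irreducible, $\Gamma$ permutes the components of $Z_{\mathbf 1_i}$ transitively, and $\chi_i$ is trivial on their common stabiliser. So $\sK_{\chi_i}$ is trivial at the generic point of $\Cont_{\mathbf 1_i}$. Since $\chi_i(\mathbf 1_i)=1$, this local system is pulled back from an open subset of $D_i$, by a map with connected fibres.

Write $\chi_i(\mathbf 1_j)=\exp(2\pi\sqrt{-1}\,c_{ij}/l)$. We have shown that $\prod_{j\neq i}s_j^{c_{ij}}$ is an $l$-th power in $\CC(D_i)$. The matrix $(c_{ij})$ is alternating modulo $l$. Hence the class $\sum_{i<j}c_{ij}(s_i)\cup(s_j)\in H^2(Y^\circ,\ZZ/l)$ has zero residue along each $D_i$. It extends to $\hX$, so it vanishes by Lemma \ref{lem:basic}. Thus all the $c_{ij}$ vanish modulo $l$.
\end{proof}

\subsection{Cancellation}

Assume that $\sS\neq\varnothing$. Let $A\subset(C\setminus S)^b$ be a fibre of the sum map to the generalised Picard variety of modulus $\sS$. Let $S'\subset C\setminus S$ be finite, and let $y_0\in S'$ have local coordinate $\pi$. Let $A^\circ\subset A$ be the set of points with no coordinate in $S'$, and $A^*\subset A^\circ$ the set of those with distinct coordinates.

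A rank one local system $\sK$ on $A^\circ$ has \emph{monodromy $\zeta$ around $y_0$} if the following holds near each point of $A$ with no coordinate in $S'\setminus\{y_0\}$. The system $\sK$ is the pull-back of the Kummer system of monodromy $\zeta$ by $\prod\pi(y_j)$, the product being over the coordinates close to $y_0$.

The next proof combines clean extension with Artin's vanishing theorem, a method used for character sums in \cite{SS22}.

\begin{lem}\label{lem:cancel}
For every $K$ there is an integer $b_0(K)$, depending also on $g$ and $\deg\sS$, with the following property. If $b\geqslant b_0(K)$ and $\sK$ has monodromy $\zeta\neq1$ around $y_0$, then $H^q_c(A^*,\sK)=0$ for $q>2b-K$.
\end{lem}

\begin{proof}
Put $\nu=2g+\deg\sS$. Extend $\sK$ by zero to the closure $\overline A$ of $A$ in $C^b$. Let $\iota$ be the inclusion in $\overline A$ of the complement of the ample divisor $\bigcup_j\{y_j=y_0\}$.

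Consider a point of $\overline A$ which has $y_j=y_0$ for some $j$, and $\nu$ distinct coordinates outside $S\cup S'$. No non-zero section of $\omega_C(\sS)$ vanishes at these $\nu$ points, so the sum map is submersive in these coordinates. They can therefore compensate any small motion of $y_j$. So near our point $(\overline A,A^\circ)$ is the product of another pair with a disc and a punctured disc, with coordinate $y_j$. As $\zeta\neq1$, the stalk of $R\iota_*\iota^*\sK$ vanishes there.

Thus the cone of $\sK\to R\iota_*\iota^*\sK$ is supported in dimension less than $\nu$. By Artin's theorem it lies in ${}^pD^{\leqslant b}$, and $\iota^*\sK$ has no cohomology in degrees greater than $b$. By \eqref{eq:perv}, $H^q_c(A^\circ,\sK)=0$ for $q>b+\nu+1$.

We now argue by induction on $K$, the case $K=0$ being trivial. Stratify $A^\circ\setminus A^*$ by the coincidences among coordinates. Take a stratum with $t\geqslant1$ multiple points and $b'\leqslant b-2t$ single points. If $b'<b_0(K-1)$, it has dimension at most $b/2+b_0(K-1)$. Otherwise, project to the multiple points and apply the induction hypothesis to the fibres; the cohomology vanishes above degree $2t+2b'-K+1\leqslant2b-K-1$. So for $b$ large, $H^q_c(A^\circ\setminus A^*,\sK)=0$ for $q>2b-K-1$. The long exact sequence concludes.
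\end{proof}

\subsection{Very unstable twists}

\begin{prop}\label{prop:unstable}
Assume that $\sS\neq\varnothing$ and that $\deg_\beta\sP\geqslant2g-1+\deg\sS$ for all positive roots $\beta$.
\begin{enumerate}
\item The formula of Theorem \ref{thm:uniform} holds.
\item Let $\Omega$ be a point, let $x\notin S$, and trivialise $\sP$ at $x$. Then in top degrees
\[
H^q_c\big(\{f\in M:f(x)\in Y^\circ\},\ \ev_x^*\chi_0\big)=0
\]
for all non-trivial rank one local systems $\chi_0$ on $Y^\circ$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{The conditions at $S$.} Let $H_\sS$ be the group of arcs of $H_\sP$ along $S$ which are trivial on $\sS$. It preserves the condition $f_{|\sS}=j$. For $\mathbf e\in(\NN^I)^S$ with sum $e\in\NN^I$, let $\Omega_{\mathbf e}$ be the variety of pairs formed by a point $o\in\Omega$ and an $H_\sS$-orbit of arcs along $S$ with jet $j_o$ and with $\ord s=\mathbf e$.

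By \eqref{eq:form}, each orbit has volume $\LL^{-\langle a,e\rangle-n\deg\sS}$. The arcs with a given jet have volume $\LL^{-n\deg\sS}$. Hence
\begin{equation}\label{eq:Omega}
\sum_{\mathbf e}[\Omega_{\mathbf e}]\LL^{-\langle a,e\rangle}=[\Omega],\qquad
\dim\Omega_{\mathbf e}-\langle a,e\rangle\leqslant\dim\Omega-\varepsilon|e|+O(1).
\end{equation}
A point of $\Omega_{\mathbf e}$ prescribes the restrictions to $\sS$ of the $s_i$, divided by their zeros along $S$; these restrictions are units. Let $\Sigma_{\mathbf e}\to\Omega_{\mathbf e}$ be the variety of global tuples $s$ with these orders and restrictions. It is of the kind considered in Lemma \ref{lem:moebius}, with $d'=d-e$.

\emph{Principal parts.} Stratify $\Sigma_{\mathbf e}$ by the orders of the zeros of $s$. Let $\mathscr Z_{\mathbf e}$ be the union of the bundles over the strata with fibre $\prod_{p\notin S}Z_p(s)$.

A section is a pair $(s,u)$ with $u\in N_\sP(F)$. Its image in $\mathscr Z_{\mathbf e}$ records $s$, together with the classes of $u$ modulo the local sections of $N_\sP$ trivial on $\sS$. By assumption $H^1((\Lie N)_\sP(-\sS))=0$. By induction along the central series of $N$, every choice of these classes is therefore realised, and the solutions $u$ form an affine space of dimension
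\[
\deg(\Lie N)_\sP+(1-g-\deg\sS)\dim N .
\]
So $M_\Omega\to\bigsqcup\mathscr Z_{\mathbf e}$ is piecewise an affine bundle of this rank.

For $e'\neq0$ we have $\dim Z_{e'}\leqslant\langle a,e'\rangle-1$. Hence the fibres of $\mathscr Z_{\mathbf e}\to\Omega_{\mathbf e}$ have dimension at most $\langle a,d-e\rangle$. By \eqref{eq:Omega} we may therefore fix $\mathbf e$.

\emph{Non-trivial characters.} Fix $K$, a point of $\Omega_{\mathbf e}$ and a stratum, and number the zeros $y_1,\dots,y_\rho$ of $s$ outside $S$. Let $e_p$ be the order of $s$ at $y_p$. The resulting finite cover of the stratum embeds in $C^\rho$. By Lemma \ref{lem:kummer}, the cohomology sheaves of $\mathscr Z_{\mathbf e}$ on it are sums of local systems $\bigotimes_p\sK_{\chi_p}$ placed in degree $\sum q_p$, where $\chi_p$ occurs in $H_c^{q_p}(Z_{e_p},\CC)$. For (2), we add $x$ to the list as an immobile point, with order $0$ and character $\chi_0$.

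We claim that, for $m$ large, a summand in which some character is non-trivial contributes only in degrees at most $2\langle a,d-e\rangle-K$.

Call a zero \emph{maximal} if $q_p=2\langle a,e_p\rangle-2$. By the bounds on $\dim Z_e$, maximal zeros have $|e_p|=1$, and the other zeros have $q_p\leqslant2\langle a,e_p\rangle-2-\varepsilon|e_p|$. So the claim follows from the dimension of $C^\rho$ unless $\sum|e_p|\leqslant K/\varepsilon$, the sum being over the zeros which are not maximal.

In that case there are at least $m-O(1)$ maximal zeros of each order $\mathbf 1_i$. So some character $\chi_i$ is carried by more than $b_0(K)$ of them. There exist $i$ and $p$ such that
\[
\zeta=\chi_p(\mathbf 1_i)\,\chi_i(e_p)\neq1 .
\]
Indeed, otherwise Lemma \ref{lem:kummer}(2) makes all the $\chi_i$ trivial, and then all the $\chi_p$ are trivial.

Move $b_0(K)$ of the zeros of order $\mathbf 1_i$ and character $\chi_i$, distinct from $y_p$, and fix all other points. The moving zeros range over a space $A^*$. Since $\chi_i(\mathbf 1_i)=1$, the local system extends across their collisions to $A^\circ$. When a moving zero turns around $y_p$, the leading coefficients of $s$ at the moving zero wind $e_p$ times, and that of $s_i$ at $y_p$ winds once. So the monodromy around $y_p$ is $\zeta$. Lemma \ref{lem:cancel} and the Leray spectral sequence prove the claim, and with it (2).

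\emph{Trivial characters.} The summands in which all characters are trivial form a direct factor of the cohomology sheaves on each stratum of $\Sigma_{\mathbf e}$. This factor is the cohomology of the family of configurations labelled by the varieties $Z_{e_p}/\Gamma$. Since $H^q_c$ has weights at most $q$, the claim shows that
\[
w\big([\mathscr Z_{\mathbf e}]-\LL^{\langle a,d-e\rangle-|d-e|}[\Sigma_{\mathbf e},z]\big)\leqslant2\dim\Omega_{\mathbf e}+2\langle a,d-e\rangle-K,
\]
with $z$ as in \eqref{eq:vol}. Now (1) follows from Lemma \ref{lem:moebius}, \eqref{eq:localfactor} and \eqref{eq:Omega}.
\end{proof}

\section{Equidistribution and models}\label{sec:equi}

\subsection{Moving a jet}

Fix a point $x\notin S$, a local coordinate $\pi$ at $x$ and an integer $b\geqslant1$. Trivialise $\sP$ near $x$. Write $J_b(Z)$ for the space of jets of $Z$ modulo $\pi^b$. Let $M^\circ=\{f\in M:f(x)\in Y^\circ\}$, and let $\ev:M^\circ\to J=J_b(Y^\circ)$ be the evaluation map.

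\begin{prop}\label{prop:lisse}
In top degrees, the sheaves $R^q\ev_!\QQ$ are locally constant.
\end{prop}

We compactify $\ev$, show that the compactification is locally trivial outside a small set, and then bound vanishing cycles as in \cite{Kat91}.

\begin{proof}
\emph{A compactification.} Let $\mathscr C\to\Aff^1$ be the blow-up of $C\times\Aff^1$ at $(x,0)$, and let $t$ be the coordinate on $\Aff^1$. The fibre $\mathscr C_0$ is the union of a copy $C'$ of $C$ and of a line $\PP^1$ with coordinate $z=\pi/t$. We still write $x$ for the section $z=0$.

Let $\widetilde\sP$ be the torsor on $\mathscr C$ whose line bundle of weight $\chi$ is the pull-back of that of $\sP$, twisted by $\sO((\deg_\chi\sP)C')$. It has degree zero on $C'$, and the same degrees as $\sP$ on $\PP^1$.

Embed $Y$ in a $\hG$-module $\mathsf V$. Choose a basis of $H^0(C,\mathsf V_\sP)$ which is adapted to a decomposition of $\mathsf V$ into weight lines and to the order of vanishing at $x$. If a basis element $v$ vanishes to order $i(v)$, then the $t^{-i(v)}v$ form a basis of the $\CC[t]$-module $H^0(\mathscr C,\mathsf V_{\widetilde\sP})$. Let $\mathbb V\to\Aff^1$ be the corresponding vector bundle.

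A point of $\mathbb V$ is a pair $(t,\phi)$, where $\phi$ is a section over $\mathscr C_t$ and is determined by its expansion $\phi(z)$ at $x$. The group $\Gm$ acts by $\tau\cdot(t,\phi(z))=(\tau t,\phi(\tau z))$. Its weights are positive, except on the coordinates of $\phi(0)$.

Let $\mathscr N\subset\mathbb V\times J$ be the closure of the set of $(t,f,\ev(f))$ with $t\neq0$ and $f\in M^\circ$. At any point $(t,\phi,\eta)$ of $\mathscr N$, the section $\phi$ takes values in $Y$, and
\[
\phi(z)\equiv\eta(tz)\pmod{z^b}.
\]
In particular $\phi(0)$ is determined by $\eta$. So $\overline M=\operatorname{Proj}\CC[\mathscr N]$ is projective over $J$, and it contains $M^\circ$ as an open subset.

A point of $\mathscr N$ defines a quasi-section: $\phi$ itself on $C$ if $t\neq0$, and $\phi_{|\PP^1}$ if $t=0$. This quasi-section determines $\phi$. Put $\nu=2g+\deg\sS$ and $\ell=\nu+b+\max a_i$. Call the point \emph{bad} if its quasi-section is not $\ell$-free. By Proposition \ref{prop:free}, applied to $C$ and to $\PP^1$, the bad points form a small set.

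\emph{Local triviality.} We claim that near a point $(t_0,\phi_0,\eta_0)$ which is not bad, the pair $(\mathscr N,\Gm\times M^\circ)$ is analytically a product over $J$.

Let $\Delta\subset\mathscr C_{t_0}$ be the union of the degenerate points of the quasi-section and, if $t_0=0$, of $C'$. Choose small neighbourhoods $\Delta_1\Subset\Delta_2$ of $\Delta$ in $\mathscr C$. For all points in a small neighbourhood $\mathscr N'$ of $(t_0,\phi_0,\eta_0)$, the section $\phi$ takes values in $\hX$ outside $\Delta_1$, and in $Y^\circ$ on $\Delta_2\setminus\Delta_1$.

Glue $\hh_{\widetilde\sP}$ on $\Delta_2$ with $\phi^*T_{\hX}$ outside $\overline{\Delta_1}$, and twist by $\sO(-\sS-\nu C')$. This gives a holomorphic vector bundle $\sE$ on $\mathscr C\times_{\Aff^1}\mathscr N'$, with a natural map to $\mathsf V_{\widetilde\sP}$.

At the central point, $H^1(\mathscr C_{t_0},\sE(-bx))=0$. If $t_0\neq0$, this is the freeness of $\phi_0$. If $t_0=0$, then $\sE_{|C'}$, twisted down by the node, is a sum of line bundles of degree $2g-1$. Moreover $\sE_{|\PP^1}$ contains $\sE_{\phi_0}$ twisted down $\nu+\max a_i$ times at the node. So the vanishing follows again from freeness.

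Let $\partial$ be a coordinate vector field on $J$ near $\eta_0$. By Grauert's theorem, after shrinking $\mathscr N'$, there is a section $\theta$ of $\sE$ whose jet at $x$ is $(\partial\eta)(tz)$. Then $(0,\theta,\partial)$ is a vector field of $\mathbb V\times J$ defined along $\mathscr N'$.

At the points of $\mathscr N'$ lying in $\Gm\times M^\circ$ we have $\sE\subset f^*T_{\hX}(-\sS)$. So $M^\circ$ is smooth there, and the field is tangent to $\Gm\times M^\circ$. These points are dense, so we have a vector field on the reduced space $\mathscr N'$ which lifts $\partial$.

Its flow preserves $t$. On $\Delta_2$ it moves the values of $\phi$ by elements of $\hh$, hence inside their $H$-orbits. Outside $\Delta_2$ all the values lie in $\hX$. So the flow preserves $\Gm\times M^\circ$ and its complement. Composing the flows of the lifts of all the coordinate fields proves the claim.

\emph{Vanishing cycles.} Pull everything back along a map from a smooth curve to $J$. Consider the extension by zero to $\overline M$ of the constant sheaf on $M^\circ$. By Proposition \ref{prop:free} it lies in ${}^pD^{\leqslant E+O(1)}$, and so do its vanishing cycles.

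Locally, $\overline M$ is the quotient by a finite group of a slice for the action of $\Gm$ on $\mathscr N$. So by the claim, the vanishing cycles are supported on the image of the bad points. By \eqref{eq:perv} they have no cohomology in top degrees. As $\overline M\to J$ is proper, the specialisation maps of $R^q\ev_!\QQ$ along every curve are isomorphisms in top degrees. Hence these sheaves are locally constant.
\end{proof}

\subsection{Changing the model at one point}

Let $\alpha$ be a simple root. Let $P_\alpha\supset B$ be the corresponding minimal parabolic subgroup, $u_{\pm\alpha}$ the root subgroups, and $\dot s$ a representative of the reflection $s_\alpha$. Put $Y_\alpha=Y^\circ\cup\dot sY^\circ$. A cocharacter $\mu$ of $\hT$ is an \emph{$\alpha$-link} if there is an arc $\gamma\in Y_\alpha(O)$ such that $\pi^\mu\gamma\in Y_\alpha(O)$. If $\mu$ is an $\alpha$-link, so are $-\mu$ and $s_\alpha\mu$.

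\begin{lem}\label{lem:link}
There is an $\alpha$-link $\mu_\alpha$ with $\langle\alpha,\mu_\alpha\rangle>0$.
\end{lem}

\begin{proof}
The stabiliser in $P_\alpha$ of a point of $Y^\circ$ has an open orbit on $P_\alpha/B=\PP^1$. So its image in $\mathrm{PGL}_2$ has positive dimension.

Suppose first that this image contains a torus. Then some $y\in P_\alpha Y^\circ$ is fixed by a cocharacter $\mu$ of $\hT$ with $c=\langle\alpha,\mu\rangle>0$. For general $v,v'\in\CC$ we have $u_{-\alpha}(v)y\in Y^\circ$ and $u_\alpha(v')y\in\dot sY^\circ$. The identity
\[
\pi^\mu\,u_{-\alpha}(v\pi^c)u_\alpha(v')y=u_{-\alpha}(v)u_\alpha(v'\pi^c)y
\]
shows that $\mu$ is a link.

Otherwise the identity component of the image is unipotent. The image then has two orbits on $\PP^1$, so $P_\alpha$ moves exactly one of the divisors, say $D_0$. Apply \eqref{eq:LST} to $\sigma=\prod_{i\neq0}s_i$, and let $\beta\neq\alpha$ be a simple root of $L$. Put $c=|\langle\lambda_0,\beta^\vee\rangle|$ and $c'=|\langle\lambda_0,\alpha^\vee\rangle|>0$.

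The cocharacter $c\alpha^\vee-c'\beta^\vee$ is orthogonal to all the $\lambda_i$, so it fixes a point of $Y^\circ$. By our assumption it is orthogonal to $\alpha$. This forces $c=0$ and $\langle\alpha,\beta^\vee\rangle=0$. Thus $\alpha$ spans a simple factor of $L$, and the other simple factors act trivially on $Z$.

The stabiliser in $P_\alpha$ of a point of $Z\cap Y^\circ$ is contained in $L$. By what precedes, it therefore contains a conjugate of $u_\alpha(\CC)$ under the factor spanned by $\alpha$. So some $y\in P_\alpha Y^\circ$ is fixed by $u_\alpha(\CC)$, and the Bruhat decomposition gives $\dot sy\in Y^\circ$. Applying to $y$ the identity $u_\alpha(\pi^{-1})=u_{-\alpha}(\pi)\,\pi^{-\alpha^\vee}\dot s\,u_{-\alpha}(\pi)$ of $\mathrm{SL}_2$, we get
\[
\pi^{\alpha^\vee}u_{-\alpha}(-\pi)y=\dot s\,u_{-\alpha}(\pi)y .
\]
So $\alpha^\vee$ is a link.
\end{proof}

For a cocharacter $\mu$, let $\sP(\mu)$ be the torsor which equals $\sP$ away from $x$, and for which a section with germ $\gamma$ at $x$ acquires the germ $\pi^\mu\gamma$. Then $\deg_\chi\sP(\mu)=\deg_\chi\sP+\langle\chi,\mu\rangle$.

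For each of the links $\mu=\mu_\alpha$ and $\mu=-s_\alpha\mu_\alpha$, fix an arc $\gamma$ as in the definition. Let $\mathsf b$ be the set of arcs congruent to $\gamma$ modulo a fixed high power of $\pi$. Then $\mathsf b$ and $\pi^\mu\mathsf b$ are cylinders in $Y_\alpha(O)$, and
\begin{equation}\label{eq:link}
\begin{gathered}
\{\text{sections of }\hX_\sP\text{ with germ in }\mathsf b\}=\{\text{sections of }\hX_{\sP(\mu)}\text{ with germ in }\pi^\mu\mathsf b\},\\
\vol(\mathsf b)\,\LL^{E(\sP)}=\vol(\pi^\mu\mathsf b)\,\LL^{E(\sP(\mu))}.
\end{gathered}
\end{equation}
The second equality holds because $E$ is the degree attached to the weight of $\varpi$.

\begin{lem}\label{lem:chain}
There is a chain $\sP=\sP_0,\dots,\sP_l$ of bounded length such that:
\begin{enumerate}
\item for each $i$, one has $\sP_{i+1}=\sP_i(\mu)$, where $\mu$ is one of the two chosen $\alpha$-links for a simple root $\alpha$ such that $\deg_\alpha\sP_i$ is bounded;
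\item $\deg_\beta\sP_l\geqslant2g+\deg\sS$ for all positive roots $\beta$.
\end{enumerate}
\end{lem}

\begin{proof}
As long as some simple root $\alpha$ has degree less than $2g+\deg\sS$, modify by $\mu_\alpha$ and then by $-s_\alpha\mu_\alpha$. The sum of these two links is $\langle\alpha,\mu_\alpha\rangle\alpha^\vee$.

As $\sP$ is $h$-dominant, there are bounded integers $n_\alpha\geqslant0$ such that performing the operation $n_\alpha$ times for each $\alpha$ would achieve (2). Suppose that $\alpha$ has been used $n_\alpha$ times and every other $\beta$ at most $n_\beta$ times. Since $\langle\alpha,\beta^\vee\rangle\leqslant0$, the degree of $\alpha$ is then at least $2g+\deg\sS$. So no $\alpha$ is ever used more than $n_\alpha$ times.
\end{proof}

The two torsors of an $\alpha$-step are $O(1)$-dominant both for $B$ and for $\dot sB\dot s^{-1}$, and their degrees $d_i$ for either Borel subgroup are at least $m-O(1)$. So for these torsors, \emph{Proposition \ref{prop:lisse} holds over the whole of $J_b(Y_\alpha)$}.

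\subsection{Sheaves in families}

\begin{lem}\label{lem:families}
Let $J$ be a smooth connected variety, $\Omega$ a variety, and $\sR$ a constructible sheaf on $\Omega\times J$ which is locally constant on each $\{o\}\times J$.
\begin{enumerate}
\item If $\Omega$ is smooth and $\sR$ is also locally constant on each $\Omega\times\{\eta\}$, then $\sR$ is locally constant.
\item If the monodromy along each $\{o\}\times J$ is unipotent, then the direct images of $\sR$ on $J$ with compact support are local systems with unipotent monodromy.
\item If, in addition to the hypothesis of (2), $\sR=R^q\psi_!\QQ$ for a morphism $\psi$, then for all constructible $\mathsf b\subset J$ and all $\eta\in J$,
\[
[R\Gamma_c(\Omega\times\mathsf b,\sR)]=[\mathsf b]\,[R\Gamma_c(\Omega\times\{\eta\},\sR)]
\]
in the Grothendieck group of mixed Hodge structures.
\end{enumerate}
\end{lem}

\begin{proof}
By generic topological triviality \cite{Ver76}, $\Omega$ has a finite partition into smooth connected varieties $\Omega'$ such that $\sR$ is locally constant on $\Omega'\times J$. This gives (2).

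In (1), it shows that $\sR$ is locally constant outside a product of two nowhere dense closed subsets. This product has codimension at least $2$, so the local system extends across it, and $\sR$ maps to the extension. On each $\{o\}\times J$ this is a generically bijective map of local systems, hence an isomorphism.

In (3), $\sR$ is a variation of mixed Hodge structure on $\Omega'\times J$. Its graded pieces are polarisable, so their monodromy along $J$ is semisimple, hence trivial. By the theorem of the fixed part, they are pulled back from $\Omega'$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:uniform}}

\subsubsection{The monodromy is unipotent}
We first show that the local systems of Proposition \ref{prop:lisse} have unipotent monodromy in top degrees. As $J_b(Y^\circ)\to Y^\circ$ is an affine bundle, it is enough to treat $b=1$.

Suppose that $(\sP,\sS)$ satisfies the hypothesis of Proposition \ref{prop:unstable}. The group $\pi_1(Y^\circ)=\ZZ^I$ is abelian. Suppose that a non-trivial character occurs in one of the local systems, and let $q$ be the largest degree in which one, say $\chi$, does. Then $H^{2n}_c(Y^\circ,R^q\ev_!\CC\otimes\chi^{-1})\neq0$. The local systems of higher degree have no cohomology after twisting by $\chi^{-1}$. So this group survives in the Leray spectral sequence, which contradicts Proposition \ref{prop:unstable}(2).

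Next, let $\sP$ be arbitrary, and prescribe in addition a value in $Y^\circ$ at a second point $x'\notin S$. Apply Lemma \ref{lem:chain} at $x'$. For a torsor occurring in an $\alpha$-step, evaluate at $x$ and at $x'$, to $Y^\circ\times J_b(Y_\alpha)$. In top degrees the direct images are locally constant in each variable, by Proposition \ref{prop:lisse}. So they are locally constant, by Lemma \ref{lem:families}(1). Thus the unipotence of the monodromy in the first variable depends neither on the jet prescribed at $x'$ nor on $b$.

This unipotence holds for $\sP_l$, by the first case applied to $\sS+x'$. By \eqref{eq:link} and Lemma \ref{lem:families}(2), it passes from $\sP_{i+1}$ to $\sP_i$. So it holds for $\sP$.

Finally, choose distinct points $x_1,\dots,x_K$ outside $S\cup\{x\}$. Partition $M^\circ$ according to the first of these points at which $f$ lies in $Y^\circ$. Each part is a family of spaces of the kind just treated, with the earlier points added to $\sS$. So Lemma \ref{lem:families}(2) applies to it. The remaining sections have dimension at most $E+n-K$, by Corollary \ref{cor:avoid}. As $K$ is arbitrary, the assertion follows.

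\subsubsection{Comparing classes}
Take a test family. After partitioning $\Omega$, we may trivialise $\sP$ near $\{x\}\times\Omega$. Apply Lemma \ref{lem:chain} at $x$. For a cylinder $\mathsf b$, let $M_i(\mathsf b)$ be the variety of pairs $(o,f)$, where $f$ is a section of the twist of $\hX$ by $\sP_{i,o}$ with jet $j_o$ on $\sS$ and with germ at $x$ in $\mathsf b$.

Let $\sP_i$ occur in an $\alpha$-step. The map $\pi_1(Y^\circ)\to\pi_1(Y_\alpha)$ is surjective. So Lemma \ref{lem:families}(3) applies in top degrees to the direct images on $\Omega\times J_b(Y_\alpha)$. A direct image of degree $q$ contributes weights at most $q+2\dim\Omega+O(1)$, so the other degrees are negligible. Hence there is a class $\mathfrak a_i$ such that
\[
[M_i(\mathsf b)]\approx\vol(\mathsf b)\,\LL^{E(\sP_i)}\mathfrak a_i
\]
for every fixed cylinder $\mathsf b\subset Y_\alpha(O)$. One may define $\mathfrak a_i$ by taking for $\mathsf b$ the arcs through a fixed point of $Y^\circ$; so it does not depend on $\alpha$.

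In \eqref{eq:link}, the volume of $\mathsf b$ is a power of $\LL$. It follows that $\LL^E\mathfrak a_i\approx\LL^E\mathfrak a_{i+1}$. Proposition \ref{prop:unstable}(1), applied to $\sP_l$ and $\sS+x$, computes $\mathfrak a_l$. Since $\Pi_S=[\hX]\LL^{-n}\Pi_{S\cup\{x\}}$, we obtain
\begin{equation}\label{eq:onepoint}
[\{(o,f)\in M_\Omega:f(x)\in Y^\circ\}]\approx\frac{[Y^\circ]}{[\hX]}\,[\Omega]\,\LL^{E+n(1-g-\deg\sS)}\Pi_S .
\end{equation}

\subsubsection{Removing the auxiliary point}
Choose distinct points $x_1,\dots,x_K\notin S$. Partition $M_\Omega$ according to the first $x_i$ at which $f$ lies in $Y^\circ$. Apply \eqref{eq:onepoint} to each part, after including the values of $f$ at $x_1,\dots,x_{i-1}$ in the test family. The main terms add up to
\[
\Big(1-\big(1-[Y^\circ]/[\hX]\big)^K\Big)[\Omega]\,\LL^{E+n(1-g-\deg\sS)}\Pi_S ,
\]
and $w(1-[Y^\circ]/[\hX])<0$. By Corollary \ref{cor:avoid}, the rest of $M_\Omega$ has dimension at most $\dim\Omega+E+n-K$. As $K$ is arbitrary, Theorem \ref{thm:uniform} is proved.\qed

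\section{Twisted products}\label{sec:twisted}

\subsection{Generalities}

Let $p:\sX=\sT\times^TX\to\sB$ be a twisted product with Fano-like base and fibre. Then $\Pic(\sX)$ is an extension of $\Pic(X)$ by $\Pic(\sB)$. Decomposing spaces of sections into weight spaces for $T$ shows that $\Eff(\sX)$ is generated by $p^*\Eff(\sB)$ and by the twists of the $T$-stable effective divisors of $X$ \cite[\S2.2]{CLT01}. If $X$ is spherical, finitely many of these divisors suffice, because the Cox ring is generated by finitely many eigenvectors. Finally $[\sX]=[X][\sB]$, so the multiplicativity of Euler products \cite[\S2.2]{Fai25a} gives
\begin{equation}\label{eq:tau}
\tau_\sS(\sX)=\tau_\sS(X)\,\tau_\sS(\sB).
\end{equation}

\subsection{Asymptotic behaviour}

We place ourselves in the setting of Theorem \ref{thm:A} or Theorem \ref{thm:B}. Let $W$ be a variety over $\Hom(\sS,\sX)$, hence over $\Hom(\sS,\sB)$. Put $\delta_\sB=p_*\delta$ and
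\[
\mathfrak x_\delta=[\Hom^\delta(C,\sX\mid W)_{\widetilde\sU}]\,\LL^{-\delta\cdot\omega_\sX^{-1}},\qquad
\mathfrak b_\delta=[\Hom^{\delta_\sB}(C,\sB\mid W)_\sU]\,\LL^{-\delta_\sB\cdot\omega_\sB^{-1}} .
\]
The following comparison assumes nothing about curves on $\sB$.

\begin{prop}\label{prop:compare}
For every $K$, one has $w(\mathfrak x_\delta-\tau_\sS(X)\mathfrak b_\delta)\leqslant w(\mathfrak b_\delta)-K$ as soon as $\delta\in\Eff(\sX)^\vee$ is far enough from the boundary.
\end{prop}

\begin{proof}
Let $\hT$ be the preimage in $\hG$ of the chosen maximal torus, and lift $T$ to $\hT$. Then $\sT\times^T\hX\to\sX$ is a $\TNS$-torsor. Take a curve of class $\delta$ on $\sX$, lying over $\psi:C\to\sB$. It pulls this torsor back to a torsor $\mathscr L$ on $C$ whose degree is determined by $\delta$. The curve then lifts, uniquely up to $\TNS$, to a section of $\hX_\sP$, where $\sP$ is the $\hT$-torsor induced by $\psi^*\sT$ and $\mathscr L$.

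Let $\Omega$ be the variety of tuples $(\psi,v,\mathscr L,j)$. Here $(\psi,v)\in\Hom^{\delta_\sB}(C,\sB\mid W)_\sU$, the torsor $\mathscr L$ lies in the appropriate component of $\Pic(C)^r$, and $j$ is a lift to $\hX_\sP$ of the jet given by $v$. A Poincar\'e bundle makes $\Omega$ a test family, with $E=\delta\cdot\omega_{\sX/\sB}^{-1}$ and
\[
[\Omega]=[\Hom^{\delta_\sB}(C,\sB\mid W)_\sU]\,\Big([\Pic^0(C)]\,\LL^{\deg\sS}\prod_{x\in S}(1-\LL_x^{-1})\Big)^r .
\]

Among the finitely many Borel subgroups containing $\hT$, choose one for which $\sP$ is $0$-dominant. Each $d_i$ is the degree of $\delta$ on a non-zero effective divisor of $\sX$ taken from a finite list. So $m\to\infty$ when $\delta\to\infty$.

The part of $M_\Omega$ where the section meets the preimage of $U$ is a $\TNS$-torsor over $\Hom^\delta(C,\sX\mid W)_{\widetilde\sU}$. Its complement has small fibres over $\Omega$, by Corollary \ref{cor:avoid}; in the toric case it is empty. Now apply Theorem \ref{thm:uniform}, with $[\hX]=(\LL-1)^r[X]$ and $n=\dim X+r$.
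\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:A} and \ref{thm:B}]
The surjection $p_*$ maps $\Eff(\sX)^\vee$ into $\Eff(\sB)^\vee$, so $\delta\to\infty$ implies $\delta_\sB\to\infty$. If $\mathfrak b_\delta\to[W]\tau_\sS(\sB)$, then $w(\mathfrak b_\delta)$ is eventually bounded above. Proposition \ref{prop:compare} and \eqref{eq:tau} give $\mathfrak x_\delta\to[W]\tau_\sS(\sX)$.

For the converse in Theorem \ref{thm:A}, let $W$ be a variety over $\Hom(\sS,\sB)$. After partitioning $W$ we may lift it to $\Hom(\sS,\sX)$. Let $\delta_\sB\to\infty$. Lift $\delta_\sB$ arbitrarily, and add a large multiple of the class of a complete intersection curve in a fibre. By the description of $\Eff(\sX)$, this produces lifts $\delta\to\infty$.

In the weight completion, $\tau_\sS(X)$ is a power of $\LL$ plus terms of lower weight, so it is invertible. By Proposition \ref{prop:compare}, $w(\mathfrak x_\delta)=w(\tau_\sS(X))+w(\mathfrak b_\delta)$ for $\delta$ far from the boundary. So if $\mathfrak x_\delta\to[W]\tau_\sS(\sX)$, then $w(\mathfrak b_\delta)$ is eventually bounded above, and $\mathfrak b_\delta\to[W]\tau_\sS(\sB)$.

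The last assertion of Theorem \ref{thm:A} is the case where $\sB$ is a point.
\end{proof}

\subsection{A fibre of complexity one}

We prove Theorem \ref{thm:C}(1). Let $\ell_1,\dots,\ell_5$ be pairwise independent linear forms on $\Aff^2\subset\PP^2$. Let $B_i$ be the line $\ell_i=0$ and $D$ the line at infinity; we use the same letters for strict transforms.

For each $i$, blow up $B_i\cap D$ to get a curve $A_i$, then $A_i\cap D$ to get $A_i''$, and then $A_i\cap A_i''$ to get $A_i'$. On the resulting surface $X$, the curves $B_i,A_i,A_i',A_i'',D$ form a chain in this order. Translations and homotheties of $\Aff^2$ act on $X$. In particular $X$ is an equivariant compactification of a vector space, so it is Fano-like, and its sixteen boundary curves freely generate $\Pic(X)$ and $\Eff(X)$. Such varieties are studied in \cite{Fai23}; here is a direct proof of what we need.

\begin{lem}
For $C=\PP^1$, the pair $(X,\Aff^2)$ satisfies strong equidistribution in the dimensional topology, hence also in the weight topology.
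\end{lem}

\begin{proof}
A curve meeting $\Aff^2$ is a point of $F^2$. For $e\in\NN^{16}$, let $\Cont_e\subset\CC((\pi))^2$ be the set of germs with contact orders $e$ along the boundary. If it is not empty, it is defined by prescribing the five numbers $\min(0,\ord\ell_i)$.

By inclusion--exclusion, its indicator function is an integral combination of the indicator functions of lattices $\Lambda\supset O^2$ defined by lower bounds on the $\ord\ell_i$. The largest lattice has coefficient $1$, and $\Cont_e$ is dense in it. For a transversal contact with $D$ it is $\pi^{-1}O^2$. The condition at $\sS$ is invariant under translations vanishing on $\sS$.

Expand the Euler product of these indicator functions, as in \cite{BH21}. The class of the moduli space becomes a sum over configurations of points labelled by pairs $(e,\Lambda)$. Each term counts sections, with prescribed principal parts along $S$, of a rank two bundle $\sE\supset\sO(-\sS)^2$. If $H^1(\sE)=0$, the term is $\LL^2$ times the product of the local volumes. In general its dimension exceeds the dimension of this product by at most $2\deg\sS$.

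Now $H^1(\sE)=0$ as soon as $\deg\sS$ points carry the lattice $\pi^{-1}O^2$. After normalisation, and counting the position of the point, every label contributes a dimension at most $0$. A label $(e,\Lambda)$ involving $D$ with $\Lambda\neq\pi^{-1}O^2$ contributes at most $-\varepsilon|e|$. So the configurations with $H^1(\sE)\neq0$ contribute a dimension at most $-\varepsilon\,\delta\cdot D+O(1)$.

Up to this error, and for fixed contact orders along $S$, the normalised class is $\LL^2$ times the volume of the condition times a coefficient of $\prod_{p\notin S}\sum_e\vol(\Cont_e)t^e$. As the boundary curves are rational, $\vol(\Cont_e)-\LL^{-1}$ has dimension at most $-2$ for $|e|=1$. Factor out sixteen zeta functions of $\PP^1\setminus S$, as in Lemma \ref{lem:moebius}. The coefficient then tends to
\[
(1-\LL^{-1})^{16(|S|-1)}\prod_{p\notin S}(1-\LL^{-1})^{16}[X]\LL^{-2}.
\]
Summing over the contact orders along $S$ gives $[W]\tau_\sS(X)$.
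\end{proof}

Let $\Gm$ act on $X$ by homotheties, and let $\sX\to\PP^1$ be the twisted product associated with a generator of $\Pic(\PP^1)$. We keep the same letters for the twisted divisors. Let $\Phi$ be the class of a fibre, and $\Theta$ the class of the twist of a general line through the origin. For the appropriate choice of generator,
\[
\Theta=B_i+A_i+2A_i'+A_i'',\qquad\Theta+\Phi=D+\sum_i(A_i+3A_i'+2A_i'').
\]
The classes $\Theta,\Phi,A_i,A_i',A_i''$ form a basis of $\Pic(\sX)$. The cone $\Eff(\sX)$ is generated by $\Phi$ and by the divisors $D,B_i,A_i,A_i',A_i''$, which we call special. The class $\Theta+\Phi$ is big, and
\[
-K_\sX=3(\Theta+\Phi)-\sum_i(A_i+4A_i'+2A_i'')=(\Theta+\Phi)+2D+\sum_i(A_i+2A_i'+2A_i'').
\]
So the rational threefold $\sX$ is Fano-like.

Let $\delta$ have degrees $23$, $143$, $1$, $10$, $1$ on $\Theta$, $\Phi$, $A_i$, $A_i'$, $A_i''$. It has degree $1$ on $D$ and on each $B_i$, so $m\delta\to\infty$ as $m\to\infty$. Suppose that $f:C\to\sX$ has class $m\delta$.

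Each special divisor is disjoint from another one, on which $f$ has positive degree. So $f(C)$ lies in no special divisor. The common zeros of the $\ell_i(f)$ lie on $B_1$ and on no exceptional divisor, so they have degree at most $m$. Hence $(\ell_1:\ell_2)$ defines a map $C\to\PP^1$ of degree at least $22m$.

By Riemann--Hurwitz, the five points $\ell_i=0$ have at least $66m+2-2g$ preimages. But the preimages of each lie on $B_i\cup A_i\cup A_i'\cup A_i''$, so there are at most $5\cdot13m=65m$ of them. Thus $\Hom^{m\delta}(C,\sX)$ is empty for $m>2g$.\qed

\subsection{A projective bundle}

We prove Theorem \ref{thm:C}(2). The hypersurface
\[
V=\{x_1y_1^4+x_2y_2^4+x_3y_3^4=0\}\subset\PP^2_x\times\PP^2_y
\]
is a Zariski-locally trivial $\PP^1$-bundle over $\PP^2_y$. Both projections have positive-dimensional fibres, so the hyperplane classes $H_x,H_y$ generate $\Eff(V)$. Moreover $-K_V=2H_x-H_y$.

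We make the anticanonical class big by adding a split $\PP^1$-bundle, a device also used in \cite{LT26}. Let $\sB=\PP(\sO\oplus\sO(2))\to\PP^2_y$, and let $\sX=V\times_{\PP^2_y}\sB$. This is a $\PP^1$-bundle over the toric threefold $\sB$. Let $H_0$ be the class of the negative section of $\sX\to V$. Then $H_x,H_y,H_0$ freely generate $\Pic(\sX)$ and $\Eff(\sX)$, and $-K_\sX=2H_x+H_y+2H_0$. So $\sX$ is Fano-like.

It remains to show that no map $C\to V$ has bidegree $(d_x,d_y)$ with $d_x>0$, $4\nmid d_x$ and $d_y>5d_x+2g$. Suppose that one exists.

If $y_1=0$ identically, then $y_2$ and $y_3$ have no common zero, so $y_2^4$ divides $x_3$ and $y_3^4$ divides $x_2$. As $4d_y>d_x$, this forces $x_2=x_3=0$ and $d_x=0$. So no $y_i$ vanishes identically. If $x_1=0$ identically, then $x_2/x_3=-(y_3/y_2)^4$, and $4$ divides $d_x$.

So the three sections $x_iy_i^4$ are non-zero. Their common zeros have degree at most $3d_x$, because the $y_i$ have no common zero. They therefore define a map to the line $\{t_1+t_2+t_3=0\}$ of degree at least $4d_y-2d_x$. The three points $t_i=0$ have at most $3d_x+3d_y$ preimages. Riemann--Hurwitz gives $4d_y-2d_x+2-2g\leqslant3d_x+3d_y$, a contradiction.\qed

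\begin{thebibliography}{BEMSV26}

\bibitem[BB23]{BB23} M. Bilu and T. Browning, \emph{A motivic circle method}, arXiv:2304.09645.

\bibitem[BDH22]{BDH22} M. Bilu, R. Das and S. Howe, \emph{Zeta statistics and Hadamard functions}, Adv. Math. 407 (2022).

\bibitem[BEMSV26]{BEMSV26} J. Bryan, B. Elek, F. Manners, G. Salafatinos and R. Vakil, \emph{The motivic class of the space of genus $0$ maps to the flag variety}, arXiv:2601.07222.

\bibitem[BF26]{BF26} M. Bilu and L. Faisant, \emph{A motivic Poisson formula for split algebraic tori with an application to motivic height zeta functions}, arXiv:2604.03162.

\bibitem[BFG26]{BFG26} C. Bernert, L. Faisant and J. Glas, \emph{Motivic counting of curves on split quintic del Pezzo surfaces}, arXiv:2603.27668.

\bibitem[BH03]{BH03} F. Berchtold and J. Hausen, \emph{Homogeneous coordinates for algebraic varieties}, J. Algebra 266 (2003).

\bibitem[BH21]{BH21} M. Bilu and S. Howe, \emph{Motivic Euler products in motivic statistics}, Algebra Number Theory 15 (2021).

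\bibitem[BHM01]{BHM01} C. P. Boyer, J. C. Hurtubise and R. J. Milgram, \emph{Stability theorems for spaces of rational curves}, Internat. J. Math. 12 (2001).

\bibitem[Bil23]{Bil23} M. Bilu, \emph{Motivic Euler products and motivic height zeta functions}, Mem. Amer. Math. Soc. 282 (2023).

\bibitem[BLV86]{BLV86} M. Brion, D. Luna and Th. Vust, \emph{Espaces homog\`enes sph\'eriques}, Invent. Math. 84 (1986).

\bibitem[Bou09]{Bou09} D. Bourqui, \emph{Produit eul\'erien motivique et courbes rationnelles sur les vari\'et\'es toriques}, Compos. Math. 145 (2009).

\bibitem[Bri07]{Bri07} M. Brion, \emph{The total coordinate ring of a wonderful variety}, J. Algebra 313 (2007).

\bibitem[Bur26]{Bur26} A. Burel, \emph{Equidistribution of curves in hypersurfaces of low degree}, arXiv:2611.17120.

\bibitem[CLNS18]{CLNS18} A. Chambert-Loir, J. Nicaise and J. Sebag, \emph{Motivic integration}, Progr. Math. 325, Birkh\"auser, 2018.

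\bibitem[CLT01]{CLT01} A. Chambert-Loir and Yu. Tschinkel, \emph{Torseurs arithm\'etiques et espaces fibr\'es}, in Rational points on algebraic varieties, Progr. Math. 199, Birkh\"auser, 2001.

\bibitem[Dim04]{Dim04} A. Dimca, \emph{Sheaves in topology}, Springer, 2004.

\bibitem[Fai23]{Fai23} L. Faisant, \emph{Geometric Batyrev--Manin--Peyre for equivariant compactifications of additive groups}, arXiv:2106.11898.

\bibitem[Fai25a]{Fai25a} L. Faisant, \emph{Motivic distribution of rational curves and twisted products of toric varieties}, arXiv:2302.07339.

\bibitem[Fai25b]{Fai25b} L. Faisant, \emph{Motivic counting of rational curves with tangency conditions via universal torsors}, arXiv:2502.11704.

\bibitem[GN10]{GN10} D. Gaitsgory and D. Nadler, \emph{Spherical varieties and Langlands duality}, Mosc. Math. J. 10 (2010).

\bibitem[Kat91]{Kat91} N. M. Katz, appendix to C. Hooley, \emph{On the number of points on a complete intersection over a finite field}, J. Number Theory 38 (1991).

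\bibitem[LRT23]{LRT23} B. Lehmann, E. Riedl and S. Tanimoto, \emph{Non-free sections of Fano fibrations}, arXiv:2301.01695.

\bibitem[LT26]{LT26} B. Lehmann and S. Tanimoto, \emph{A counterexample to Manin's Conjecture for almost Fano varieties}, arXiv:2611.08890.

\bibitem[Mus02]{Mus02} M. Musta\c t\u a, \emph{Singularities of pairs via jet schemes}, J. Amer. Math. Soc. 15 (2002).

\bibitem[Pas17]{Pas17} B. Pasquier, \emph{A survey on the singularities of spherical varieties}, EMS Surv. Math. Sci. 4 (2017); arXiv:1510.03995.

\bibitem[PS08]{PS08} C. Peters and J. Steenbrink, \emph{Mixed Hodge structures}, Springer, 2008.

\bibitem[SS22]{SS22} W. Sawin and M. Shusterman, \emph{M\"obius cancellation on polynomial sequences and the quadratic Bateman--Horn conjecture over function fields}, Invent. Math. 229 (2022).

\bibitem[SW22]{SW22} Y. Sakellaridis and J. Wang, \emph{Intersection complexes and unramified $L$-factors}, J. Amer. Math. Soc. 35 (2022).

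\bibitem[Ver76]{Ver76} J.-L. Verdier, \emph{Stratifications de Whitney et th\'eor\`eme de Bertini--Sard}, Invent. Math. 36 (1976).

\end{thebibliography}

\end{document}
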